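\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}
\declaretheorem[numberlike=theorem]{claim}
\declaretheorem[numberlike=theorem,style=definition]{definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\Neg}{\mathrm{neg}}
\newcommand{\rev}{\mathrm{rev}}

\title{Approximating Pairwise Spanners and Uniform-Cost\\
Directed Steiner Forest within $\tO(\sqrt n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
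\maketitle

\begin{abstract}
We give an $\tO(\sqrt n)$-approximation algorithm for the pairwise spanner
problem in directed graphs with polynomially bounded integer lengths. The
previous ratio was $O(n^{3/5+\eps})$ for unit lengths~\cite{CDKL20}, and
$O(n^{4/7+\eps})$ for the special case of uniform-cost Directed Steiner
Forest~\cite{AB24}. The new ratio is the one that Berman et al.~\cite{BBMRY13}
obtained for directed $k$-spanners. For uniform-cost Directed Steiner Forest we
also achieve it online.

The main step is an exact-to-approximate reduction for distances in a randomly
rounded flow, in the spirit of the recent one for minimum-cost flow~\cite{HJS26}. A
random sample of the LP solution yields approximate potentials that have few
negative edges. We show that $O(\log n)$ such potentials combine into walks that
meet the distance bounds \emph{exactly} and use few edges outside the sample.
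\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{pairwise spanner} problem asks for the sparsest subgraph that keeps
given pairs of vertices close. The input is a directed graph $G=(V,E)$ with $n$
vertices, edge lengths $\ell$, and a set of demands $(s,t,B)$. We want a
smallest $E'\subseteq E$ with $\dist_{E'}(s,t)\le B$ for every demand. Taking
$B=\dist_G(s,t)$ gives the \emph{distance preserver} problem. Taking one demand
per edge, with $B=k\cdot\dist_G(s,t)$, gives the \emph{directed $k$-spanner}
problem. Taking all lengths to be zero gives \emph{Directed Steiner Forest}
(DSF) with uniform costs.

These problems are hard to approximate within $2^{\log^{1-\eps}n}$ under standard
assumptions, already for directed $k$-spanners~\cite{EP07}, and all known ratios
are polynomial. For directed $k$-spanners, the work of~\cite{BGJRW12,DK11} led to
the $\tO(\sqrt n)$-approximation of Berman, Bhattacharyya, Makarychev,
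Raskhodnikova and Yaroslavtsev~\cite{BBMRY13}.\footnote{The notation $\tO$
suppresses factors polylogarithmic in $n$. Lengths are non-negative integers
bounded by a polynomial in $n$.} Their algorithm rounds a flow LP and adds
shortest-path trees at about $\sqrt n$ random \emph{hubs}. The trees are
affordable because a spanner of a connected graph has at least $n-1$ edges.

With arbitrary demands, the optimum can be far smaller than one tree. Algorithms
for this case have relied on junction trees, which were developed for DSF with
general costs~\cite{CCC99,CEGS11,FKN12} and give the ratio $O(n^{2/3+\eps})$
there~\cite{BBMRY13}. Chlamt\'a\v{c}, Dinitz, Kortsarz and
Laekhanukit~\cite{CDKL20} obtained $O(n^{3/5+\eps})$ for pairwise spanners and
distance preservers with unit lengths, and for uniform-cost DSF. Abboud and
Bodwin~\cite{AB24} improved the last of these to $O(n^{4/7+\eps})$ through
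extremal bounds on reachability preservers. To our knowledge, these are the best
ratios to date.

A polynomial gap thus remains between arbitrary demands and the all-edges case.
Can arbitrary demands be handled within $\tO(\sqrt n)$ as well?

\paragraph{Our result: $\tO(\sqrt n)$ for arbitrary demands.}
We show that they can, without relaxing any distance bound.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
There is a randomized polynomial-time algorithm for the pairwise spanner problem
that always returns a feasible solution, of expected size
$O(\sqrt n\log^3 n)\cdot\OPT$.
\end{restatable}

The guarantee holds against the flow LP, so it also bounds the integrality gap.
It covers distance preservers and uniform-cost DSF, and it extends to undirected
graphs at the loss of a factor $2$.

\paragraph{Our approach: exact distances from approximate potentials.}
Haeupler, Jiang and Saranurak~\cite{HJS26} recently reduced exact minimum-cost
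flow to a weak primal-dual approximation, in which the congestion may be large as
long as the cost is nearly right. Their reduction rests on two observations.
An approximate potential has little total weight on its negative edges, and a
logarithmic number of residual rounds removes the error entirely. We carry the second idea over to LP rounding, where oversampling resembles congestion slack.

Let $x$ be an LP solution, and let $H$ contain each edge $e$ independently with
probability $\min\{1,qx_e\}$. Edges outside $H$ are called \emph{paid}. The proof
of \cref{thm:main} has three parts.
\begin{enumerate}
\item \textbf{Approximate Potentials from a Sample.} If a potential on a vertex
set $U$ has no negative edge in $H$, then its negative edges have $x$-mass
$\tO(|U|/q)$. This is the counting argument of~\cite{BBMRY13}, which we use also
when the bound is much larger than $1$.
\item \textbf{Exact-to-Approximate Boosting.} One such potential gives walks
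whose length is slightly too large. With $O(\log n)$ potentials, each computed on
a residual instance left by the previous one, we obtain walks with no error in
length and $\tO(1+|U|/q)$ paid edges.
\item \textbf{Hubs at Every Price.} For each demand that $H$ does not satisfy,
there is a number $h$ such that $\tilde\Omega(qh)$ vertices lie on feasible walks
with $O(h)$ paid edges. Expensive hubs are therefore plentiful, and we need to
sample few of them.
\end{enumerate}

The first two parts give a statement about sampled flows that does not mention
demands.

\begin{restatable}{theorem}{corethm}\label{thm:core}
Let $x\in\mathbb{R}_{\ge0}^E$, let $q>0$, and sample $H$ as above. With
probability $1-O(n^{-5})$, the following holds for every $U\subseteq V$, every
$s\in U$, and every distribution $\mu$ over paths in $G[U]$ that start at $s$
and satisfy $\Pr_{P\sim\mu}[e\in P]\le x_e$ for all $e$.

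With probability at least $9/10$ over $P\sim\mu$, every vertex $v$ of $P$ can be
reached from $s$ by a walk that has length at most $\ell(P[s,v])$ and has
$O(\log n+|U|\log^3 n/q)$ paid edges.
\end{restatable}

Two features of this approach deserve mention.
\begin{enumerate}
\item The number of paid edges is governed by $|U|/q$, however many edges the
paths have. Long paths, for which~\cite{CDKL20} turn to junction trees, need no
separate treatment.
\item The sampling probabilities depend on neither $\OPT$ nor the number of
demands. This gives the online algorithm below, which improves the competitive
ratios $O(n^{2/3+\eps})$ of~\cite{GLQ21} and $O(n^{3/5+\eps})$ of~\cite{BL25}.
\end{enumerate}

\begin{restatable}{theorem}{onlinethm}\label{thm:online}
There is a randomized polynomial-time online algorithm for uniform-cost Directed
Steiner Forest that is $O(\sqrt n\log^4 n)$-competitive against an oblivious
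adversary.
\end{restatable}

All of our results are for uniform edge costs, and we do not improve the ratio
$O(n^{2/3+\eps})$ for DSF with general costs. We also prove no new lower bound.

\section{Overview}

We outline the three parts in turn. Here we suppress logarithmic factors and take
$q\approx\sqrt n$, so that $H$ has about $\sqrt n\cdot\OPT$ edges. For a demand
$(s,t,B)$, the LP provides a random $s$--$t$ path $P$ of length at most $B$ that
uses each edge $e$ with probability at most $x_e$.

\subsection{Approximate Potentials from a Sample}

Given a potential $\phi$ on $U$, an edge $(a,b)$ is \emph{negative} if
$\ell(a,b)+\phi(a)-\phi(b)<0$. The sample misses a fixed edge set $F$ with
probability at most $e^{-qx(F)}$, and there are only $n^{O(|U|)}$ potentials with
polynomially bounded values. So a potential with no negative edge in $H$ has
negative edges of total $x$-mass about $|U|/q$ at most. In other words, a typical
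LP path inside $U$ meets at most
\[
K\approx |U|/q
\]
negative edges.

Suppose that $K\ll1$, and let $\phi$ be the distance from $s$ in $H[U]$. Then some
LP path has no negative edge, and hence $H$ satisfies the demand. This is how
\cite{BBMRY13} treat demands whose feasible paths span few vertices. We need to
understand what remains true when $K\gg1$.

\subsection{Exact-to-Approximate Boosting}

Allow paid edges, but add a penalty $\lambda$ to the length of each one. Let
$\phi$ be the penalized distance from $s$. No edge of $H$ is negative, and no edge
has reduced length below $-\lambda$. Summing along a typical LP path $P$, every
vertex $v$ of $P$ has an $s$--$v$ walk $Q$ with
\begin{equation}\label{eq:overview}
\ell(Q)+\lambda\cdot(\text{number of paid edges of }Q)\le\ell(P[s,v])+\lambda K.
\end{equation}
If all lengths are zero, this says that $Q$ has at most $K$ paid edges, which is
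all we need for DSF.

\paragraph{The obstacle.}
With lengths, no single $\lambda$ works. A large $\lambda$ allows $Q$ to be too
long by $\lambda K$. A small $\lambda$ allows $Q$ to have many paid edges. This is
the familiar duality gap of Lagrangian relaxation for constrained shortest
paths~\cite{HZ80}.

\paragraph{Residual rounds.}
The second kind of failure has a useful side effect. If $Q$ has $2K$ paid edges,
then \eqref{eq:overview} shows that $Q$ is \emph{shorter} than $P[s,v]$ by at least
$\lambda K$. We therefore stop the search at any vertex whose walk has collected
$2K$ paid edges, and call that vertex \emph{frozen}. The frozen vertices are the
sources of a residual instance. They have a surplus in length, and this surplus
covers the error of a round with a larger penalty.

We begin with a penalty so small that the error vanishes by integrality. With the
constants chosen properly, the penalty can double in each round. A surplus cannot
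exceed the length of $P$, so after $O(\log n)$ rounds no vertex on the remaining
part of $P$ is frozen. Each round adds $O(K)$ paid edges.

\paragraph{Comparison with boosting for minimum-cost flow.}
We take the idea of boosting in rounds from~\cite{HJS26}. Both arguments accept a large congestion slack,
charge the error of a potential to its negative edges, and pass what is left to a
residual instance. A related reduction for shortest paths appears
in~\cite{RHMGZ23}. We use no theorem of either paper as a black box, and we do not
need the DAG projections of~\cite{HJS26}. The residual instance there is given by
reweighting and reversing edges, and its optimum shrinks in each round. Here it
is given by moving the sources, and the scale of the error grows, because each
round is financed by the one before it.

\subsection{Hubs at Every Price}

Let $C_h$ be the set of vertices $v$ that have an $s$--$v$ walk and a $v$--$t$
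walk, each with at most $h$ paid edges, of total length at most $B$.

Suppose that $|C_h|\gtrsim qh$. A random set of about $n/(qh)$ hubs then meets
$C_h$. Connecting every terminal to and from every hub costs $O(h)$ per connection,
or about $n/q$ per terminal, whatever $h$ is. As there are at most $2\,\OPT$
terminals, the total is about $\sqrt n\cdot\OPT$.

Suppose instead that $|C_h|\ll qh$ for all $h$. Every LP path lies in $C_n$. If
most of them lie in $C_h$, then boosting with $U=C_h$ shows that almost as many lie
in $C_{h/2}$. We descend in this way until $K\ll1$, where $H$ satisfies the demand.

\paragraph{Connection to previous work.}
Combining LP rounding with random hubs is standard
\cite{BGJRW12,DK11,FKN12,BBMRY13}, and~\cite{CDKL20} connect their hubs to the
terminals by paths with few edges. Those works classify a demand before sampling,
by the number of vertices on its feasible paths. We classify it after sampling,
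and we charge a hub only for the edges that the sample lacks.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and demands.}
The graph $G=(V,E)$ is simple and directed, with $n\ge2$ vertices. Lengths lie in
$\{0,1,\dots,W\}$, where $1\le W\le n^{O(1)}$. Paths are simple, while walks may
repeat vertices. We write $P[u,v]$ for the subpath of $P$ from $u$ to $v$, and
$G^\rev$ for $G$ with all edges reversed. An edge and its reversal are identified
whenever we speak of $x$ or $H$. For $F\subseteq E$, let $x(F)=\sum_{e\in F}x_e$.

There is at least one demand, and at most one for each ordered pair. Each demand
$(s,t,B)$ has $s\ne t$ and $\dist_G(s,t)\le B$. We may assume that $B$ is an
integer smaller than $nW$. A \emph{feasible path} for the demand is an $s$--$t$
path of length at most $B$. The set of endpoints of demands is denoted by $T$.
Throughout, we set
\[
R=\lceil\log_2(nW)\rceil,\qquad M=(R+3)nW,\qquad
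\Gamma=\ln\bigl(2n^7(nM+2)\bigr).
\]
Both $R$ and $\Gamma$ are $O(\log n)$.

\paragraph{Paid edges.}
Once $H\subseteq E$ is fixed, the edges of $E\setminus H$ are \emph{paid}. Let
$\dist^h(u,v)$ be the least length of a $u$--$v$ walk in $G$ with at most $h$ paid
edges, counted with multiplicity. It is $\infty$ if there is no such walk. An
optimal walk can be found by a shortest-path computation on $h+1$ copies of $G$,
in which paid edges lead from each copy to the next.

\subsection{The flow LP}

A vector $x\in\mathbb{R}^E_{\ge0}$ \emph{supports} a demand if there is a
distribution $\mu$ over its feasible paths with $\Pr_{P\sim\mu}[e\in P]\le x_e$
for all $e\in E$. In that case, Markov's inequality gives
\begin{equation}\label{eq:markov}
\Pr_{P\sim\mu}\bigl[\,|P\cap F|\ge a\,\bigr]\le x(F)/a
\qquad\text{for all }F\subseteq E\text{ and }a>0.
\end{equation}
The flow LP~\cite{DK11,CDKL20} minimizes $x(E)$ over the vectors that support
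every demand. We denote its value by $\LP$. The following standard facts are
proved in \cref{app:lp}.

\begin{restatable}{lemma}{lplemma}\label{lem:lp}
An optimal solution of the flow LP can be computed in polynomial time, and
$|T|/2\le\LP\le\OPT$.
\end{restatable}

\subsection{Potentials}

\begin{definition}[Potential]\label{def:potential}
A \emph{potential} is a triple $\Phi=(U,A,\phi)$, where $U\subseteq V$ is
nonempty, $A\subseteq U$, and $\phi:U\to[0,M]\cup\{\infty\}$ is finite on $A$. We
require that, for some integer $1\le K\le n$, all finite values of $\phi$ are
multiples of $1/K$. The set of \emph{negative edges} of $\Phi$ in $G$ is
\[
\Neg(\Phi)=\{(a,b)\in E:\ a\in A,\ b\in U,\ \phi(b)>\phi(a)+\ell(a,b)\}.
\]
Negative edges in $G^\rev$ are defined in the same way.
\end{definition}

\begin{definition}[Faithful set]\label{def:faithful}
A set $H\subseteq E$ is \emph{$\eta$-faithful} to $x$ if, both in $G$ and in
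$G^\rev$, every potential $\Phi=(U,A,\phi)$ with $\Neg(\Phi)\cap H=\emptyset$
satisfies $x(\Neg(\Phi))\le\eta|U|$.
\end{definition}

Since the definition quantifies over all potentials, we may apply it to potentials
that depend on $H$.

\section{Approximate Potentials from a Sample}\label{sec:sample}

In this section we show that a random sample is faithful. The proof is the union
bound of~\cite{BBMRY13}, taken over potentials where they take it over
arborescences. The statement is also close in spirit to the sampling lemma of
Karger, Klein and Tarjan~\cite{KKT95}.

\begin{lemma}\label{lem:sample}
Let $x\in\mathbb{R}_{\ge0}^E$ and $q>0$. Let $H$ contain each edge $e$
independently with probability $\min\{1,qx_e\}$. Then $H$ is $(\Gamma/q)$-faithful
to $x$ with probability at least $1-4n^{-5}$.
\end{lemma}

\begin{proof}
For any fixed $F\subseteq E$,
\[
\Pr[F\cap H=\emptyset]=\prod_{e\in F}\bigl(1-\min\{1,qx_e\}\bigr)\le e^{-qx(F)}.
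\]
We count the potentials with $|U|=u$. There are $n$ choices for $K$ and at most
$n^u$ choices for $U$. Each vertex of $U$ is either in $A$ or not, and takes one
of at most $nM+2$ values. So there are at most $(2n^2(nM+2))^u$ such potentials.

If one of them has $x(\Neg(\Phi))>\Gamma u/q$, then $H$ misses $\Neg(\Phi)$ with
probability at most $e^{-\Gamma u}=(2n^7(nM+2))^{-u}$. Hence the condition fails
in $G$ with probability at most $\sum_{u\ge1}n^{-5u}\le2n^{-5}$. The same bound
holds in $G^\rev$.
\end{proof}

\section{Boosting Approximate Potentials}\label{sec:boost}

This section is deterministic. Its goal is the following theorem, which holds
equally in $G^\rev$.

\begin{theorem}[Boosting]\label{thm:boost}
Let $H$ be $\eta$-faithful to $x$, let $s\in U\subseteq V$, and let $1\le K\le n$
be an integer. There is a set $N\subseteq E$ with
\[
x(N)\le(R+1)\,\eta\,|U|
\]
that has the following property. If $P$ is a path in $G[U]$ that starts at $s$ and
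has $|P\cap N|\le K/2$, then
\[
\dist^{(R+1)K}(s,v)\le\ell(P[s,v])\qquad\text{for every vertex $v$ of $P$.}
\]
\end{theorem}

We first deduce \cref{thm:core}.

\corethm*
\begin{proof}
By \cref{lem:sample}, we may assume that $H$ is $\eta$-faithful with
$\eta=\Gamma/q$. Put $X=(R+1)\eta|U|$ and $K=\lceil20X\rceil$, so that
$(R+1)K=O(\log n+|U|\log^3n/q)$. If $K>n$, then the prefix $P[s,v]$ is itself a
suitable walk. Otherwise, apply \cref{thm:boost}. By Markov's inequality,
$|P\cap N|>K/2$ has probability at most $2X/K\le1/10$.
\end{proof}

\subsection{The Rounds}

We run rounds $r=0,1,\dots,R$. Round $r$ uses the penalty
\[
\lambda_r=2^r/K.
\]
Its input is a set $S_r\subseteq U$ of \emph{sources}, with an $s$--$z$ walk
$Q_r(z)$ for each $z\in S_r$. We start with $S_0=\{s\}$, where $Q_0(s)$ is the
empty walk.

\paragraph{One round.}
A round is a run of Dijkstra's algorithm on $G[U]$ in which some vertices are not
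scanned. Each vertex $v$ has a label $\phi_r(v)$. If the label is finite, $v$ also
has a counter $p(v)$ and a walk $Q(v)$. Initially every source $z$ has
$\phi_r(z)=\ell(Q_r(z))$, $p(z)=0$ and $Q(z)=Q_r(z)$. All other labels are $\infty$.

While some vertex with a finite label has not been extracted, extract such a
vertex $a$ with the smallest label, and proceed as follows.
\begin{itemize}
\item If $p(a)=K$, declare $a$ \emph{frozen}.
\item Otherwise, \emph{scan} $a$. For each edge $e=(a,b)$ of $G[U]$, let $c_e=1$ if
$e$ is paid and $c_e=0$ if not. If $\phi_r(a)+\ell(e)+\lambda_rc_e<\phi_r(b)$, set
\[
\phi_r(b)\gets\phi_r(a)+\ell(e)+\lambda_rc_e,\qquad
p(b)\gets p(a)+c_e,\qquad Q(b)\gets Q(a)\circ e.
\]
\end{itemize}

\paragraph{The residual instance.}
The next source set $S_{r+1}$ consists of the vertices frozen in round $r$, and
$Q_{r+1}(z)=Q(z)$ for each of them. Let $A_r$ be the set of vertices scanned in
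round $r$, and define
\[
\Phi_r=(U,A_r,\phi_r),\qquad N_r=\Neg(\Phi_r),\qquad N=N_0\cup\dots\cup N_R.
\]

\subsection{Correctness}

\begin{lemma}\label{lem:round}
At the end of round $r\le R$, the following hold.
\begin{enumerate}[(a)]
\item If $\phi_r(v)<\infty$, then $Q(v)$ is an $s$--$v$ walk of length
$\phi_r(v)-\lambda_rp(v)$ with at most $(r+1)K$ paid edges. Moreover, $v$ is
either scanned or frozen.
\item Every $z\in S_r$ has $\phi_r(z)\le\ell(Q_r(z))$.
\item Let $e=(a,b)$ be an edge of $G[U]$ with $a\in A_r$. Then
$\phi_r(b)\le\phi_r(a)+\ell(e)+\lambda_r$. If $e\notin N_r$, then
$\phi_r(b)\le\phi_r(a)+\ell(e)$.
\item $\Phi_r$ is a potential, and $x(N_r)\le\eta|U|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lengths and penalties are non-negative. So vertices are extracted in
non-decreasing order of their labels, and the data of a vertex never change after
its extraction. Labels never increase, which gives (b). After $a$ is scanned,
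each edge $e=(a,b)$ of $G[U]$ satisfies
\begin{equation}\label{eq:relaxed}
\phi_r(b)\le\phi_r(a)+\ell(e)+\lambda_rc_e.
\end{equation}
Together with the definition of $N_r$, this gives (c).

For (a), the walk $Q(v)$ consists of a source walk $Q_r(z)$ followed by a path in
the search forest. That path has $p(v)$ paid edges, and the formula for the length
follows from the update rule. Only vertices with $p<K$ are scanned, so $p(v)\le K$.
By induction on $r$, the walk $Q_r(z)$ has at most $rK$ paid edges. Every vertex
with a finite label is eventually extracted, and is then scanned or frozen.

For (d), each round adds less than $nW$ to the length of a walk. Every finite label
is therefore at most
\[
(r+1)nW+\lambda_rK\le(R+1)nW+2^R\le M.
\]
All finite labels are multiples of $1/K$, so $\Phi_r$ is a potential. By
\eqref{eq:relaxed}, no edge of $H$ is negative. Faithfulness now gives
$x(N_r)\le\eta|U|$.
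\end{proof}

\begin{proof}[Proof of \cref{thm:boost}]
The bound on $x(N)$ follows from \cref{lem:round}(d). Fix a path $P$ as in the
theorem, and write $L(v)=\ell(P[s,v])$. Call a vertex $z$ of $P$ an
\emph{$r$-checkpoint} if
\[
z\in S_r\qquad\text{and}\qquad\ell(Q_r(z))\le L(z)-\lfloor2^{r-1}\rfloor.
\]
The source $s$ is a $0$-checkpoint. There is no $(R+1)$-checkpoint, because lengths
are non-negative and $L(z)<nW\le2^R$.

\begin{claim}\label{clm:step}
Let $z$ be an $r$-checkpoint with $r\le R$. Let $z'$ be the first vertex of $P$, at
or after $z$, that is frozen in round $r$. If there is none, let $z'$ be the last
vertex of $P$. Then every vertex $v$ of $P[z,z']$ satisfies
$\dist^{(R+1)K}(s,v)\le L(v)$. If $z'$ is frozen in round $r$, then it is an
$(r+1)$-checkpoint.
\end{claim}

\begin{proof}
The label of $z$ is finite by \cref{lem:round}(b). Move along $P[z,z']$ and apply
parts (a) and (c). A vertex before $z'$ with a finite label is not frozen, so it
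is scanned, and its successor has a finite label too. At most $K/2$ edges of $P$
lie in $N_r$. Summing (c) along $P[z,v]$, we obtain for each $v$ on $P[z,z']$ that
\begin{align*}
\phi_r(v)&\le\ell(Q_r(z))+\bigl(L(v)-L(z)\bigr)+\lambda_r\cdot K/2\\
&\le L(v)-\lfloor2^{r-1}\rfloor+2^{r-1}\\
&\le L(v)+\tfrac12.
\end{align*}
The walk $Q(v)$ has integer length at most $\phi_r(v)$, and $L(v)$ is an integer.
Hence $\ell(Q(v))\le L(v)$. By (a), this walk has at most $(R+1)K$ paid edges.

If $z'$ is frozen, then $z'\in S_{r+1}$ and $p(z')=K$. Thus
\[
\ell(Q_{r+1}(z'))=\phi_r(z')-\lambda_rK\le L(z')+\tfrac12-2^r.
\]
By integrality, $\ell(Q_{r+1}(z'))\le L(z')-2^r$. So $z'$ is an $(r+1)$-checkpoint.
\end{proof}

Apply \cref{clm:step} repeatedly, starting from the $0$-checkpoint $s$. Since no
$(R+1)$-checkpoint exists, in some round $r\le R$ the vertex $z'$ is not frozen,
and so is the last vertex of $P$. The subpaths $P[z,z']$ from these rounds cover
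$P$, which proves the theorem.
\end{proof}

\section{The Approximation Algorithm}\label{sec:algorithm}

We now prove \cref{thm:main}. Define the \emph{prices}
\[
h_j=2^{j+1}(R+1)\qquad\text{for }j=0,1,\dots,J,
\]
where $J$ is the least non-negative integer with $h_J\ge n$. Note that
$J\le\log_2n$. Set
\begin{equation}\label{eq:params}
\alpha=\frac{\sqrt n}{\ln n},\qquad
q=16(J+1)(R+1)^2\,\Gamma\,\alpha=O(\sqrt n\log^3n),\qquad
\eta=\frac{\Gamma}{q}.
\end{equation}

\subsection{Algorithm}

\begin{enumerate}
\item \textbf{Sample.} Compute an optimal solution $x$ of the flow LP. Put each
edge $e$ into $H$ independently with probability $\min\{1,qx_e\}$, and buy $H$.
\item \textbf{Choose hubs.} For each $j\in\{0,\dots,J\}$, put each vertex into
$Z_j$ independently with probability $\min\{1,\,6\ln n/(\alpha h_j)\}$.
\item \textbf{Connect.} For each $j$, each hub $z\in Z_j$ and each terminal
$\tau\in T$, buy one walk attaining $\dist^{h_j}(\tau,z)$ and one attaining
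$\dist^{h_j}(z,\tau)$, whenever the respective value is finite. Paid edges are
always defined with respect to $H$.
\item \textbf{Repair.} Buy a shortest path for each demand that is still
unsatisfied.
\end{enumerate}

The rounds of \cref{sec:boost} are needed only in the analysis.

\subsection{Correctness}

Step 4 makes the output feasible. We show that it is rarely needed. For a demand
$(s,t,B)$ and $0\le j\le J$, let
\[
U_j=\{v\in V:\ \dist^{h_j}(s,v)+\dist^{h_j}(v,t)\le B\}.
\]

\begin{lemma}[Hubs at some price]\label{lem:hubs}
Suppose that $x$ supports the demand $(s,t,B)$ and that $H$ is $\eta$-faithful to
$x$. Then $\dist_H(s,t)\le B$, or $|U_j|\ge\alpha h_j$ for some $j$.
\end{lemma}

\begin{proof}
Assume that $|U_j|<\alpha h_j$ for all $j$. Let $P$ be drawn from a distribution
over feasible paths that witnesses the support of the demand. Write
$\theta=1/(2(J+1))$. By \eqref{eq:params},
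\[
8(R+1)^2\eta\alpha=\theta.
\]
Every feasible path has fewer than $n\le h_J$ edges, so $V(P)\subseteq U_J$ always.

\medskip\noindent\emph{Descending by one price.}
We claim that, for $1\le j\le J$,
\begin{equation}\label{eq:descend}
\Pr\bigl[V(P)\subseteq U_j\text{ and }V(P)\not\subseteq U_{j-1}\bigr]\le\theta.
\end{equation}
The event is empty unless $s,t\in U_j$, so assume that both lie in $U_j$. Let
$K=2^j$. Then $(R+1)K=h_{j-1}<n$, and in particular $K\le n$. Apply
\cref{thm:boost} with $U=U_j$ twice, once in $G$ from $s$ and once in $G^\rev$ from
$t$. This gives two sets $N$ and $N'$, each of $x$-mass at most
\[
(R+1)\,\eta\,\alpha h_j=2K(R+1)^2\eta\alpha=K\theta/4.
\]
By \eqref{eq:markov}, each of the events $|P\cap N|>K/2$ and $|P\cap N'|>K/2$ has
probability at most $\theta/2$. Suppose that neither occurs and that
$V(P)\subseteq U_j$. Then every vertex $v$ of $P$ satisfies
\[
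\dist^{h_{j-1}}(s,v)+\dist^{h_{j-1}}(v,t)
\le\ell(P[s,v])+\ell(P[v,t])\le B.
\]
Hence $V(P)\subseteq U_{j-1}$, which proves \eqref{eq:descend}.

\medskip\noindent\emph{The lowest price.}
Summing \eqref{eq:descend} over $j$ gives
$\Pr[V(P)\subseteq U_0]\ge1-J\theta>0$. In particular, $s\in U_0$. Let $\phi(v)$ be
the distance from $s$ to $v$ using only edges of $H$ inside $U_0$, and let $A$ be
the set of vertices where $\phi$ is finite. Then $\Phi=(U_0,A,\phi)$ is a potential
with no negative edge in $H$. Therefore
\[
x(\Neg(\Phi))\le\eta\,\alpha h_0=2(R+1)\eta\alpha\le\theta.
\]
By \eqref{eq:markov}, with probability at least $1-(J+1)\theta=1/2$ the path $P$
lies in $U_0$ and avoids $\Neg(\Phi)$. Fix such a path. Starting from $\phi(s)=0$,
each of its edges $(a,b)$ in turn has $a\in A$ and $\phi(b)\le\phi(a)+\ell(a,b)$.
Thus $\dist_H(s,t)\le\phi(t)\le\ell(P)\le B$.
\end{proof}

\begin{lemma}\label{lem:fail}
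With probability at least $1-3n^{-4}$, all demands are satisfied before Step 4.
\end{lemma}

\begin{proof}
By \cref{lem:sample}, $H$ is $\eta$-faithful except with probability
$4n^{-5}\le2n^{-4}$. Fix a faithful $H$ and a demand $(s,t,B)$ that $H$ does not
satisfy. By \cref{lem:hubs}, $|U_j|\ge\alpha h_j$ for some $j$. The set $U_j$ is
determined by $H$, and $Z_j$ is independent of $H$. Hence
\[
\Pr[Z_j\cap U_j=\emptyset]\le\exp\Bigl(-\frac{6\ln n}{\alpha h_j}\,|U_j|\Bigr)\le n^{-6}.
\]
If $z\in Z_j\cap U_j$, then Step 3 buys an $s$--$z$ walk and a $z$--$t$ walk of
total length $\dist^{h_j}(s,z)+\dist^{h_j}(z,t)\le B$. A union bound over the at
most $n^2$ demands finishes the proof.
\end{proof}

\subsection{Size and Complexity}

\mainthm*
\begin{proof}
All steps take polynomial time, by \cref{lem:lp} and the description of $\dist^h$
in \cref{sec:prelim}. Step 1 buys at most $q\cdot\LP$ edges in expectation. In
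Step 3, each walk for a hub in $Z_j$ adds at most $h_j$ edges to $H$. The expected
number of edges added in this step is therefore at most
\begin{equation}\label{eq:hubcost}
\sum_{j=0}^{J}|T|\cdot\frac{6n\ln n}{\alpha h_j}\cdot2h_j
=12(J+1)\,|T|\,\sqrt n\,\ln^2n=O(\sqrt n\log^3n)\cdot|T|.
\end{equation}
Step 4 adds at most $n^2$ edges, so by \cref{lem:fail} it adds $O(1)$ in
expectation. Since $1\le|T|/2\le\LP$, the expected size of the output is
$O(\sqrt n\log^3n)\cdot\LP$, and $\LP\le\OPT$.
\end{proof}

For an undirected instance, replace each edge by two opposite arcs. This at most
doubles the optimum, and forgetting directions turns a directed solution into an
undirected one that is no larger.

\section{Online Directed Steiner Forest}\label{sec:online}

In the online problem, $G$ is known in advance and the pairs $(s,t)$ arrive one
at a time. Each pair must be connected on arrival, and bought edges cannot be
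returned. We take all lengths and all bounds $B$ to be zero, put $W=1$, and keep
the parameters \eqref{eq:params}. Repeated pairs are ignored, so there are at most
$n^2$ arrivals.

\onlinethm*
\begin{proof}
We maintain $x$ by the doubling method of Alon et al.~\cite{AAABN06}.

\paragraph{The algorithm.}
Start with $x_e=1/|E|$ for every edge. Draw independent thresholds $\rho_e$
uniformly from $[0,1]$, and draw the hub sets $Z_0,\dots,Z_J$ as in Step 2. When
$(s,t)$ arrives, do the following.
\begin{enumerate}
\item While a minimum directed $s$--$t$ cut has $x$-capacity less than $1$, double
$x_e$ on its edges.
\item Buy $H=\{e:\rho_e\le qx_e\}$.
\item For each $j$ and each $z\in Z_j$, buy an $s$--$z$ walk with at most $h_j$ edges
outside the current $H$, provided that one exists and that no walk from $s$ to $z$
has yet been bought at price $h_j$. Do the same for a $z$--$t$ walk.
\item If $s$ still cannot reach $t$ along bought edges, buy an $s$--$t$ path.
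\end{enumerate}

\paragraph{The fractional solution.}
Let $E^*$ be an optimal solution for the whole sequence. Each doubling raises
$x(E)$ by less than $1$. It also doubles some edge of $E^*$ whose value is below $1$,
and this can happen at most $\lceil\log_2|E|\rceil$ times for each edge. So there
are $O(\OPT\cdot\log n)$ doublings, and $x(E)=O(\OPT\cdot\log n)$ at the end. After
step 1, the max-flow min-cut theorem and flow decomposition show that $x$ supports
the new demand.

\paragraph{The cost.}
The evolution of $x$ does not depend on the random choices. At each arrival, $H$
is therefore distributed as in \cref{lem:sample} for the current $x$, and it is
independent of the hubs. As in the proof of \cref{lem:fail}, except with
probability $4n^{-5}+n^{-6}$, either $H$ connects $s$ to $t$ or some $Z_j$ contains
a vertex $z\in U_j$. In the second case, an $s$--$z$ walk and a $z$--$t$ walk have
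been bought by the end of step 3, at this arrival or an earlier one. Hence step 4
buys $O(1)$ edges in expectation over the whole sequence.

The set $H$ only grows, and its expected final size is at most
$q\cdot x(E)=O(\sqrt n\log^4n)\cdot\OPT$. Step 3 buys at most two walks for each
combination of a terminal, a price $h_j$ and a hub in $Z_j$. Each such walk adds at
most $h_j$ edges, so \eqref{eq:hubcost} bounds their expected total. Finally,
$|T|\le2\,\OPT$.
\end{proof}

\appendix
\section{Missing Proof in Section~\ref{sec:prelim}}\label{app:lp}

\lplemma*
\begin{proof}
For a demand $(s,t,B)$, form the graph with vertex set $V\times\{0,\dots,B\}$. Each
edge $e=(a,b)$ of $G$ has a copy from $(a,i)$ to $(b,i+\ell(e))$ for every $i$ with
$i+\ell(e)\le B$. We ask for a unit flow from $(s,0)$ to $\{t\}\times\{0,\dots,B\}$
that puts a total of at most $x_e$ on the copies of each edge $e$.

If $x$ supports the demand, then lifting the feasible paths gives such a flow.
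Conversely, decompose such a flow into paths and cycles, and discard the cycles.
Each path projects to an $s$--$t$ walk of length at most $B$. Removing closed
subwalks leaves a feasible path and increases the use of no edge. So these
constraints describe exactly the vectors that support the demand. Since $B<nW$,
they form a linear program of polynomial size.

The indicator vector of a feasible solution supports every demand, so
$\LP\le\OPT$. If $x$ supports every demand, then the edges incident to any terminal
have $x$-mass at least $1$. Each edge has two endpoints, so $|T|\le2\,x(E)$.
\end{proof}

\paragraph{AI Disclosure.}
This paper, including its proofs, was written by an AI system.

\end{document}
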